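\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\def\Proof{\medskip\noindent {\it Proof --- \ }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\ssb}{\mathsf{b}}
\newcommand{\ssc}{\mathsf{c}}
\newcommand{\vth}{\vartheta}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf The correlation length of the massless XXZ chain\\[4pt] at every temperature.}

\vspace{30pt}

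{\bf Abstract}

\vspace{12pt}

\parbox{12.5cm}{\small
We determine the large-distance behaviour of the transverse two-point function of the XXZ spin-1/2 chain at any positive temperature. In zero field and for every anisotropy $-1<\Delta\le 1$, the Heisenberg antiferromagnet included, the correlation length is given exactly by the unique solutions of two explicit systems of Bethe equations. This proves the prediction of the quantum transfer matrix method with no restriction on the temperature and no convergence hypothesis. We deduce the low-temperature law of conformal field theory, together with its logarithmic correction at the isotropic point.}
\end{center}

\vspace{20pt}

\section*{Introduction}

When an integrable model is equivalent to free fermions, its two-point functions are Fredholm determinants, and their decay can be extracted from a Riemann--Hilbert problem, at positive temperature as well as in the ground state \cite{IIKS,GKS}. With interaction, the determinant gives way to an average over dual fields or to a series of multiple integrals. The asymptotics obtained from these objects \cite{IS,KKMST} rest on formal steps or on convergence hypotheses. The generalised sine kernel of \cite{GIK} was studied as one stage of this programme, whose aim is to compute large-distance asymptotics from the Hamiltonian and to test universality on them. Here we reach that aim, by another route, for a thermal two-point function of the XXZ chain.

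The expected answer comes from the quantum transfer matrix \cite{Suzuki,Koma}. Takahashi \cite{Takahashi} expressed the correlation length through an infinite system of Bethe equations, which Nomura and Yamada \cite{NY} studied numerically for the Heisenberg antiferromagnet. Kl\"umper \cite{Kluemper} and Destri and de Vega \cite{DdV} recast the method in terms of non-linear integral equations. These derivations assume that the Trotter limit commutes with the other limits, that the equations have the expected solution, and that this solution gives the dominant eigenvalue. G\"ohmann, Goomanee, Kozlowski and Suzuki \cite{GGKS} made the method rigorous at sufficiently high temperature. Faulmann, G\"ohmann and Kozlowski \cite{FGK} solved the integral equations at sufficiently low temperature in a non-zero field, and identified the dominant eigenvalue within the part of the spectrum that these equations describe. At a general temperature one had Araki's theorem \cite{Araki}, which gives exponential decay but not its rate.

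Consider the Hamiltonian
\begin{equation*}
H=\sum_n\Big\{\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}+\Delta(\sigma^z_n\sigma^z_{n+1}-1)-h\,\sigma^z_n\Big\}\,,\qquad \Delta>-1\,,
\end{equation*}
its Gibbs state on the infinite chain at temperature $T$, and the function
\begin{equation*}
G(m,t)=(-1)^m\,\big\langle \sigma_0^-\;\e^{itH}\sigma_m^+\e^{-itH}\big\rangle_T\,.
\end{equation*}
We first show that $G(m,t)\sim\mathcal A\,\e^{-m/\xi}$ with $\mathcal A>0$, for all values of the parameters and throughout a space-like cone (Theorem \ref{thm:OZ}). Our main result is the value of $\xi$ for $h=0$ and $-1<\Delta\le1$. Write $\Delta=\cos\zeta$ with $\zeta=\pi\nu$ and $0\le\nu<1$, and set
\begin{equation}\label{data}
\tau=\frac{\sin\zeta}{\zeta\,T}\,,\qquad
\vth(x)=\frac1\pi\arctan\big(\cot\zeta\,\tanh\nu x\big)\,,\qquad
D(x)=\frac{\nu\,\sin^2\zeta\,\coth\nu x}{\sinh^2\nu x+\sin^2\zeta}\,.
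\end{equation}
At $\nu=0$ these formulae are understood as limits. Let $k\in\{0,1\}$ and $\ell_j=j-(1-k)/2$. To a sequence $x_1>x_2>\dots>0$ with $x_j=\OO(1/j)$ we attach the following functions of $x>0$:
\begin{gather}
Z(x)=\tau D(x)-k\,\vth(x)+\sum_{l\ge1}\big[\vth(x-x_l)+\vth(x+x_l)-2\vth(x)\big]\,,\label{Zinf}\\
N(x)=\#\{j: x_j>x\}\,,\qquad S(x)=\frac k2+N(x)-Z(x)\,.\label{NS}
\end{gather}
We call the sequence a {\it $k$-solution} if $Z$ crosses the level $\ell_j$ at $x_j$ and nowhere else, that is, if
\begin{equation}\label{cross}
\big(Z(x)-\ell_j\big)(x_j-x)\ge0\qquad\text{for all $j$ and all $x>0$}\,.
\end{equation}
Theorem \ref{thm:main} states that for every $T>0$ there is exactly one $0$-solution and exactly one $1$-solution, and that their functions $S_0$, $S_1$ give
\begin{equation}\label{xi}
\frac1\xi=2\int_0^\infty\frac{S_1(x)-S_0(x)}{\sinh x}\,\dd x\,.
\end{equation}
Theorem \ref{thm:lowT} then yields $1/\xi\sim\pi(1-\nu)T/v$ as $T\to0$, where $v=2\pi\sin\zeta/\zeta$ is the sound velocity. This is the prediction of conformal field theory, with the Luttinger liquid exponent $1-\nu$. For the Heisenberg antiferromagnet, where $2G(m,0)=(-1)^m\langle\sigma^z_0\sigma^z_m\rangle_T$, we also prove the logarithmic correction of \cite{NY}. We do not obtain a formula for $\xi$ when $h\neq0$, where the Bethe roots are complex, and we do not evaluate $\mathcal A$.

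Several ingredients are borrowed. The transfer operator below comes from the Poisson representation of spin chains \cite{AN}; it is a continuous matrix product operator in the sense of \cite{TTW}. Following a Perron--Frobenius eigenvector from the free fermion point is the idea of Yang and Yang \cite{YY}, developed for homogeneous models in \cite{Koz,DKKMT}. The partial fraction expansion of Section \ref{sec:neg} is that of Pronko and Stroganov \cite{PS}, and the identity of Section \ref{sec:low} is a form of the dilogarithm argument of \cite{KBP}. The new work lies in controlling the Bethe equations uniformly in the temperature and the Trotter number. For $\Delta\ge0$ this rests on a bound with an explicit numerical margin. For $\Delta\le0$ it rests on a positive vector which the Gaudin matrix maps to a positive vector.

Section \ref{sec:op} expresses $\xi$ through two eigenvalues of a positive compact operator. Section \ref{sec:Bethe} solves the Bethe equations of its finite approximations. Section \ref{sec:xi} passes to the limit and proves \eqref{xi}, and Section \ref{sec:low} treats low temperatures. The Fourier transforms we need are collected in the Appendix.

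\section{Reduction to a transfer operator}\label{sec:op}

\subsection{The kernel}

Put $\beta=1/T$. Conjugation by $\sigma^z$ on the odd sites removes the factor $(-1)^m$ from $G$ and turns $-H$ into $\sum_n(W_{n,n+1}-2+h\sigma^z_n)$. With $p_\uparrow$, $p_\downarrow$ the two spin projectors,
\begin{equation}
W=2(\sigma^+\!\otimes\sigma^-+\sigma^-\!\otimes\sigma^+)+2(1+\Delta)(p_\uparrow\otimes p_\downarrow+p_\downarrow\otimes p_\uparrow)+2(p_\uparrow\otimes p_\uparrow+p_\downarrow\otimes p_\downarrow)\,.
\end{equation}
Thus $W=\sum_{r=1}^6w_rE_r\otimes F_r$, where $w_r>0$ and $E_r$, $F_r$ are matrix units. The two terms with $E_r=\sigma^\pm$ are called hops.

Let $\Omega$ be the set of finite families $\omega$ of marks $(s_i,r_i)$ with $0<s_1<\dots<s_p<\beta$ and $1\le r_i\le6$. It carries the finite measure $\prod_iw_{r_i}\dd s_i$, in which the empty family has mass one. Define $\sT(\omega,\omega')$ as the trace over $\mathbb C^2$ of the time-ordered product of
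\begin{itemize}
\item a matrix $F_r$ at each mark $(s,r)$ of $\omega$;
\item a matrix $E_r$ at each mark $(s,r)$ of $\omega'$;
\item a matrix $\e^{(s'-s)h\sigma^z}$ on each interval $(s,s')$ into which these marks cut $(0,\beta)$.
\end{itemize}
Since $0\le\sT(\omega,\omega')\le2\e^{\beta|h|}$, this is the kernel of a Hilbert--Schmidt operator $\sT$ on $L^2(\Omega)$. The operators $\sT^\pm(s)$ are defined likewise, with an extra $\sigma^\pm$ at time $s$.

Expand $\e^{-\beta H}$ in its Dyson series in $W$ and take the trace site by site. For an open chain of $L$ sites this gives
\begin{equation}\label{dyson}
\operatorname{tr}\e^{-\beta H}=\e^{-2\beta(L-1)}\big(1_\emptyset,\sT^L1_\emptyset\big)\,.
\end{equation}
Inserting $\sigma^\pm$ at a given site and imaginary time $s$ replaces the corresponding factor $\sT$ by $\sT^\pm(s)$.

The charge of $\omega$ is the number of its marks with $E_r=\sigma^+$ minus the number with $E_r=\sigma^-$. Let $\Omega_k$ be the set of families of charge $k$. The kernel $\sT$ vanishes unless $\omega$ and $\omega'$ have the same charge, and we write $\sT_k$ for its restriction to $\Omega_k$. For $\sT^\mp(s)$, the charge of $\omega'$ must be that of $\omega$ plus $\pm1$.

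\begin{prop}\label{prop:PF}
For $k=0,1$ the operator $\sT_k$ has an algebraically simple eigenvalue $\Lambda_k>0$, whose right and left eigenfunctions $\varphi_k$, $\tilde\varphi_k$ are positive almost everywhere. The rest of its spectrum lies in a disc of smaller radius.
\end{prop}

\Proof Let $\Omega_k^\circ\subset\Omega_k$ consist of the families with exactly $k$ marks. The kernel is positive on $\Omega^\circ_k\times\Omega^\circ_k$.

Take $\omega\in\Omega_k\setminus\Omega_k^\circ$. Each of its marks prescribes the spin just before and just after it. Between two cyclically consecutive marks, place one hop of $\omega'$ if the prescribed spins disagree, and none otherwise. This gives a set of $\omega'$ of positive measure on which $\sT(\omega,\omega')>0$. These $\omega'$ consist of hops and have no more marks than $\omega$. If $\omega$ itself consists of hops, two consecutive ones are opposite and need no insertion, so $\omega'$ has fewer marks.

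Hence every $\omega$ leads to $\Omega_k^\circ$ in finitely many steps. The same holds with the two arguments exchanged, so $\sT_k$ is irreducible. By Jentzsch's theorem \cite[Theorem V.6.6]{Schaefer}, the spectral radius of an irreducible compact operator with non-negative kernel is positive and is a simple eigenvalue, with positive right and left eigenfunctions.

Finally, let $\sT_kf=\lambda f$ with $|\lambda|=\Lambda_k$. Then $\sT_k|f|\ge\Lambda_k|f|$, and pairing with $\tilde\varphi_k$ shows that equality holds. So $f(\omega')$ has the phase of $\lambda f(\omega)$ for almost all $\omega,\omega'\in\Omega_k^\circ$, which forces $\lambda=\Lambda_k$. \qed

\subsection{Asymptotic behaviour of $G(m,t)$}

\begin{theorem}\label{thm:OZ}
Let $\Delta>-1$, $h\in\R$ and $T>0$. Then $1/\xi:=\ln(\Lambda_0/\Lambda_1)$ is positive, and there are $\mathcal A,\delta,c>0$ such that
\begin{equation}
G(m,t)=\mathcal A\,\e^{-m/\xi}\big(1+\OO(\e^{-\delta m})\big)\,,\qquad m\to+\infty\,,
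\end{equation}
uniformly for real $|t|\le cm$. Both $\xi$ and $\mathcal A$ are real-analytic in $(\Delta,h,T)$.
\end{theorem}

\Proof Normalise by $(\tilde\varphi_k,\varphi_k)=1$. The Gibbs state is the limit of those of open chains \cite{Araki}, so \eqref{dyson} and Proposition \ref{prop:PF} give
\begin{equation*}
G(m,is)=\Lambda_0^{-m-1}\big(\tilde\varphi_0,\sT^-(0)\,\sT_1^{m-1}\,\sT^+(s)\,\varphi_0\big)\,,\qquad 0\le s\le\beta\,.
\end{equation*}
Rotations of the time circle commute with $\sT$, hence fix $\varphi_k$ and $\tilde\varphi_k$. Therefore
\begin{equation*}
\mathcal A=(\Lambda_0\Lambda_1)^{-1}\big(\tilde\varphi_0,\sT^-(0)\varphi_1\big)\big(\tilde\varphi_1,\sT^+(s)\varphi_0\big)
\end{equation*}
does not depend on $s$. It is positive, because the kernels $\sT^\pm$ are non-negative and do not vanish between $\Omega_0^\circ$ and $\Omega_1^\circ$. The spectral gap of $\sT_1$ gives $\delta_1>0$ such that $g(t)=G(m,t)-\mathcal A\e^{-m/\xi}$ satisfies
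\begin{equation}\label{imag}
|g(is)|\le C\e^{-(1/\xi+\delta_1)m}\,,\qquad 0\le s\le\beta\,.
\end{equation}
Since $G(m,0)\to0$ by \cite{Araki}, we have $1/\xi>0$. After rescaling time to $(0,1)$ and moving the weights into the kernels, the operators depend analytically on the parameters. So do their simple eigenvalues and the associated projectors, and hence $\xi$ and $\mathcal A$.

It remains to reach real times. By the KMS condition, $g$ is analytic and bounded by $1+\mathcal A$ in the strip $0<\Im t<\beta$. For real $t$, the difference $J(t)=g(t+i\beta)-g(t)$ is the expectation of a commutator. Put $\mu=1/\xi+2\delta_1$. The Lieb--Robinson bound \cite{LR} gives $c_1>0$ such that $|J|+|J'|\le C\e^{-\mu m}$ for $|t|\le c_1m$. Set
\begin{equation*}
g_1(t)=\frac1{2i\beta}\int_{-c_1m}^{c_1m}J(s)\coth\frac{\pi(s-t)}\beta\,\dd s\,.
\end{equation*}
For $|\Re t|\le c_1m-1$ we have $g_1=\OO(m\e^{-\mu m})$, and $g+g_1$ takes the same values on the two edges of the strip. Thus $g+g_1$ is holomorphic and bounded on a cylinder, and it obeys \eqref{imag} on the central circle. Hadamard's three-circle theorem bounds it by $C\exp\{-(1/\xi+\delta_1)(1-2c/c_1)m\}$ for $|\Re t|\le cm$. Taking $c$ small concludes the proof. \qed

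\subsection{Approximation by six-vertex transfer matrices}

From now on $h=0$ and $-1<\Delta\le1$. For $0<\nu<1$ and $0<U<\pi$, put
\begin{equation}
\sa=\sin\nu(\pi-U)\,,\qquad \ssb=\sin\nu U\,,\qquad \ssc=\sin\pi\nu\,.
\end{equation}
Consider the periodic six-vertex transfer matrix on $2M$ sites, with weights $(\sa,\ssb,\ssc)$ on the odd sites and $(\ssb,\sa,\ssc)$ on the even ones. In the sector with $M-k$ down spins it is a primitive non-negative matrix. Let $\Lambda_k^{(M)}$ be its Perron--Frobenius eigenvalue.

We call {\it Trotter sequence} for $(\nu,\tau)$ any sequence of parameters $(M,\nu_M,U_M)$ with
\begin{equation}
M\to\infty\,,\qquad \nu_M\to\nu\,,\qquad MU_M\to\pi\tau\,.
\end{equation}
The value $\nu=0$ is allowed.

\begin{prop}\label{prop:Trotter}
Along any Trotter sequence, $\sa^{-2M}\Lambda^{(M)}_k\to\e^{-2\beta}\Lambda_k$.
\end{prop}

\Proof Let $\check R$ act on $\mathbb C^2\otimes\mathbb C^2$ with diagonal entries $\sa$ for parallel spins and $\ssc$ for opposite spins, and with the entry $\ssb$ for the exchange of opposite spins. Put $\epsilon=\beta/2M$. Then $\ssb/\sa=2\epsilon+\mathrm o(\epsilon)$ and $\ssc/\sa=1+2\epsilon\Delta+\mathrm o(\epsilon)$, so that
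\begin{equation}\label{gate}
\e^{2\epsilon}\,\check R/\sa=1+\epsilon\sum_rw_r^{(M)}E_r\otimes F_r\,,\qquad w_r^{(M)}\to w_r\,.
\end{equation}

Cut $(0,\beta)$ into $2M$ slots of length $\epsilon$. Let $\sT^{(M)}(\omega,\omega')$ vanish if $\omega$ or $\omega'$ has two marks in one slot. Otherwise, let $F_{(i)}$ and $E_{(i)}$ be the matrices which $\omega$ and $\omega'$ place in slot $i$, equal to the identity if there is no mark, and put
\begin{equation*}
\sT^{(M)}(\omega,\omega')=\operatorname{tr}\big[F_{(1)}E_{(1)}\,E_{(2)}F_{(2)}\,F_{(3)}E_{(3)}\cdots E_{(2M)}F_{(2M)}\big]\prod_{(s,r)\in\omega'}\frac{w_r^{(M)}}{w_r}\,.
\end{equation*}
By dominated convergence, $\sT^{(M)}\to\sT$ in Hilbert--Schmidt norm. The spectral radius of $\sT_k^{(M)}$ therefore tends to $\Lambda_k$.

Denote by $s_i$ the spin between the two matrices of slot $i$. The trace equals
\begin{equation*}
\sum_{s}\ \prod_{i\ \mathrm{even}}\langle s_i|F_{(i)}F_{(i+1)}|s_{i+1}\rangle\prod_{i\ \mathrm{odd}}\langle s_i|E_{(i)}E_{(i+1)}|s_{i+1}\rangle\,,
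\end{equation*}
so $\sT^{(M)}$ is a product of two operators which factors through $(\mathbb C^2)^{\otimes2M}$. Exchanging the factors preserves the non-zero spectrum. Summing over the marks with \eqref{gate}, the exchanged product is the matrix
\begin{equation*}
\e^{2\beta}\sa^{-2M}\sum_{u_1,\dots,u_{2M}}\ \prod_{i\ \mathrm{odd}}\langle s_i,u_{i-1}|\check R|u_i,s_i'\rangle\prod_{i\ \mathrm{even}}\langle u_{i-1},s_i'|\check R|s_i,u_i\rangle\,,\qquad u_0=u_{2M}\,.
\end{equation*}
The odd factors are vertices with weights $(\sa,\ssb,\ssc)$. After $s_i$ and $s_i'$ are reversed for even $i$, the even factors are vertices with weights $(\ssb,\sa,\ssc)$, and charge $k$ corresponds to $M-k$ down spins. \qed

\section{Resolution of the Bethe equations}\label{sec:Bethe}

\subsection{The equations and their dressed form}

Fix $k\in\{0,1\}$ and $M\ge2$ such that $n=M-k$ is even, and let $(\nu,U)\in(0,1)\times(0,\pi)$. Put $\vth_\psi(x)=\pi^{-1}\arctan(\cot\nu\psi\,\tanh\nu x)$, so that $\vth=\vth_\pi$, and let $\chi_0=M(\vth_U+\vth_{\pi-U})$. We study real solutions $x_1>\dots>x_n$, with $x_{n+1-j}=-x_j$, of
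\begin{equation}\label{BAE}
\chi(x_j)=\frac{n+1}2-j\,,\qquad\text{where}\qquad \chi(x)=\chi_0(x)-\sum_{l=1}^n\vth(x-x_l)\,.
\end{equation}
The algebraic Bethe Ansatz \cite{KBI} provides a vector, analytic in the roots and the parameters, which for such a solution satisfies the eigenvalue equation of the transfer matrix with the value
\begin{equation}\label{eigen}
2(\sa\ssb)^M\prod_{j=1}^{n/2}\Big(1+\frac{\sin^2\zeta}{\sinh^2\nu x_j}\Big)\,.
\end{equation}
With $K=\vth'$, the Jacobian of \eqref{BAE} is the Gaudin matrix $\mathcal G_{jl}=\chi'(x_j)\delta_{jl}+K(x_j-x_l)$.

For functions on $(0,\infty)$, let $\sK$ denote convolution of the odd extension with $K$:
\begin{equation}
\sK g(x)=\int_0^\infty\big[K(x-y)-K(x+y)\big]g(y)\,\dd y\,,\qquad \sK1_{(y,\infty)}(x)=\vth(x-y)+\vth(x+y)\,.
\end{equation}
Let $\sR$ be defined in the same way from the resolvent kernel $R$ of \eqref{A:R}, so that $(1+\sK)^{-1}=1-\sR$ on bounded functions.

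On $(0,\infty)$ put $Z=M/2-\chi$, and define $N$ and $S$ by \eqref{NS}. Then $Z(x_j)=\ell_j$, $Z(\infty)=k(\nu-1/2)$ and $\chi=\chi_0-\sK[n/2-N]$. By \eqref{A:d},
\begin{equation}\label{bare}
Z=(1+\sK)d_M-\sK[k/2+N]\,,\qquad\text{where}\qquad d_M(x)=\frac M\pi\arctan\frac{\sin U}{\sinh x}\,.
\end{equation}
Substituting $k/2+N=S+Z$ and inverting $1+\sK$, we obtain the dressed equation
\begin{equation}\label{dressed}
Z=d_M-\sR S\,.
\end{equation}
A solution is called {\it regular} if \eqref{cross} holds for $1\le j\le n/2$. In that case $|S|\le1/2$ on $(x_{n/2},x_1)$.

\subsection{The regime $\Delta\ge0$}

\begin{lemma}\label{lem:pos}
Let $\nu\le1/2$. A regular solution satisfies $|S|\le\ell_1\le1$ and $d_M(x_1)\ge1/4$. Moreover $Z'<0$ wherever $Z\ge\ell_1$, and $\mathcal G$ is positive definite.
\end{lemma}

\Proof Let $\Sigma=\sup|S|$. By \eqref{A:norms}, $|\sR S|\le\Sigma/2$ and $|(\sR S)'|\le\Sigma/\pi$. Regularity and \eqref{dressed} give
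\begin{equation*}
-\tfrac12\le S=\tfrac k2-d_M+\sR S\le\tfrac12(k+\Sigma)\quad\text{on }(x_1,\infty)\,,\qquad
-\tfrac12\Sigma\le S=\tfrac M2-d_M+\sR S\le\tfrac12\quad\text{on }(0,x_{n/2})\,.
\end{equation*}
Hence $\Sigma\le\max\{1/2,(k+\Sigma)/2\}$, which means $\Sigma\le(1+k)/2=\ell_1$.

Where $Z\ge\ell_1$ we therefore have $d_M\ge\ell_1/2\ge1/4$. At such a point,
\begin{equation*}
-d_M'=\frac M\pi\,\sin\Big(\frac{\pi d_M}M\Big)\,\frac{\cosh x}{\sqrt{\sinh^2x+\sin^2U}}\ \ge\ \frac M\pi\sin\frac{\pi\ell_1}{2M}\ \ge\ 0.45\,\ell_1\,,
\end{equation*}
because $\sin y\ge0.9\,y$ on $[0,\pi/4]$. Thus $-Z'\ge(0.45-1/\pi)\ell_1>0$. In particular $\chi'(x_j)>0$ for all $j$. Since $\widehat K\ge0$, the matrix $\mathcal G$ is positive definite. \qed

\subsection{The regime $\Delta\le0$}\label{sec:neg}

Here $K\le0$ and $|K|$ decreases on $(0,\infty)$, so $-\sK$ has a non-negative kernel. The norm of $\sR$ is unbounded as $\nu\to1$, and a different argument is needed.

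\begin{lemma}\label{lem:neg}
Let $\nu\ge1/2$. Every solution is regular and satisfies $|S|\le1/2$, and $\mathcal G$ is positive definite.
\end{lemma}

\Proof Put $\gamma=\nu(\pi-2U)$, so that $|\gamma|<\zeta$. Consider the even, $i\pi/\nu$-periodic function
\begin{equation*}
f(x)=\frac{(\cosh2\nu x-\cos\gamma)^M}{\prod_{j=1}^n\big(\cosh2\nu(x-x_j)-\cos\zeta\big)}\,,
\end{equation*}
whose poles are simple and lie at $x_j\pm i\pi/2$. Let $Q(x)=\prod_j\sinh\nu(x-x_j)$. For real $x$, the argument of $\sinh\nu(x+i\psi)$ is $\pi/2-\pi\vth_\psi(x)$. Hence, with $Z=M/2-\chi$ on the whole line,
\begin{equation*}
f(x+i\pi/2)=\frac{\mathfrak m(x)\,\e^{i\pi(Z(x)+k/2)}}{Q(x)}\,,\qquad \mathfrak m(x)>0\,.
\end{equation*}
We have $Z(x_j)+k/2=j+k-1/2$, and $Q'(x_j)$ has the sign $(-1)^{j-1}$. The residue of $f$ at $x_j+i\pi/2$ is thus $i(-1)^k\varpi_j/2\pi$, where $\varpi_j=2\pi\,\mathfrak m(x_j)/|Q'(x_j)|>0$. Comparing poles and the behaviour at $\pm\infty$, we find
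\begin{equation*}
f(x)=\Pi_k(x)-(-1)^k\sum_j\varpi_j\,\vth_{\pi/2}'(x-x_j)\,,
\end{equation*}
with $\Pi_0=1$ and $\Pi_1(x)=\cosh2\nu x+\cos\zeta\sum_j\cosh2\nu x_j-M\cos\gamma$.

Now take the real part at $x+i\pi/2$, using $2\Re\,\vth'_{\pi/2}(x+i\pi/2)=K(x)$. This gives
\begin{equation}\label{key}
(-1)^k\,\frac{2\,\mathfrak m(x)\cos\pi\big(Z(x)+k/2\big)}{Q(x)}=\mathfrak p_k(x)-\sum_j\varpi_jK(x-x_j)\,,
\end{equation}
where $\mathfrak p_0=2$. Since $\cos\zeta\le0$, and $n+1=M$ when $k=1$,
\begin{equation*}
\mathfrak p_1(x)=2M\cos\gamma-2\cos\zeta\Big(\cosh2\nu x+\sum_j\cosh2\nu x_j\Big)\ge2M(\cos\gamma-\cos\zeta)>0\,.
\end{equation*}
The right-hand side of \eqref{key} is therefore positive. It follows that $Z$ meets $\ell_1+\mathbb Z$ only at the roots. Letting $x\to x_j$ in \eqref{key} gives
\begin{equation*}
\chi'(x_j)\,\varpi_j+\sum_lK(x_j-x_l)\,\varpi_l=\mathfrak p_k(x_j)>0\,.
\end{equation*}
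So $Z'(x_j)<0$, the solution is regular and $|S|\le1/2$. Finally, $\mathcal G$ is symmetric, its off-diagonal entries are non-positive, and it maps the positive vector $\varpi$ to a positive vector. Such a matrix is positive definite. \qed

\begin{lemma}\label{lem:escape}
Let $\nu$ vary in a compact subset of $[1/2,1)$. Uniformly in $M$, the root $x_1$ stays bounded when $MU$ is bounded, and tends to $0$ when $MU\to0$.
\end{lemma}

\Proof Sum \eqref{bare} over the points $x_1,\dots,x_p$. The terms $\vth(x_j-x_l)$ with $j,l\le p$ cancel. We also have
\begin{equation*}
\vth(x_j+x_l)-2\vth(x_j)\le|\vth(x_j)|\le\nu-\tfrac12\,,\qquad \sK d_M\le0\,,\qquad \sum_{j\le p}\ell_j=\tfrac12(p^2+kp)\,.
\end{equation*}
With $N_p(x)=\#\{j>p:x_j>x\}$, this yields
\begin{equation}\label{sumrule}
(1-\nu)(p^2+kp)\le\sum_{j\le p}\big(d_M-\sK N_p\big)(x_j)\,.
\end{equation}
By \eqref{dressed} and Lemma \ref{lem:neg}, $N\le d_M+C$. Moreover $d_M\le MU/(\pi\sinh x)$.

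Suppose that one of the two assertions fails, and pass to a subsequence along which each root converges in $[0,\infty]$. Let $p\ge1$ be the number of roots tending to $\infty$ in the first case, and the number with a positive limit in the second. It is finite, by the bound on $N$. In both cases $N_p$ is supported in a fixed bounded interval, where it is at most $C/y$, while the kernel of $\sK$ is $\OO(y\,\e^{-2\nu x})$ there. By dominated convergence the right-hand side of \eqref{sumrule} tends to $0$, which is impossible. \qed

\subsection{Identification of the dominant eigenvalue}

\begin{prop}\label{prop:finite}
For each $(\nu,U)\in(0,1)\times(0,\pi)$ there is exactly one regular solution. It is real-analytic in $(\nu,U)$ and satisfies $|S|\le1$. Furthermore,
\begin{equation}\label{logL}
\ln\frac{\Lambda_k^{(M)}}{\sa^{2M}}=\ln2+\mathcal B_M-2\int_0^\infty\frac{S(x)}{\sinh x}\,\dd x\,,
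\end{equation}
with $\mathcal B_M$ as in \eqref{A:B}.
\end{prop}

\Proof Since $\mathcal G$ is invertible, a regular solution extends uniquely and analytically to nearby parameters. The extension is symmetric by uniqueness. It is regular by Lemma \ref{lem:neg} when $\nu\ge1/2$. When $\nu\le1/2$ it is regular because the inequalities $Z'<0$ on $[0,x_1]$ and $Z<\ell_1$ on $(x_1,\infty]$, which follow from Lemma \ref{lem:pos}, persist.

On compact sets of parameters the roots are bounded, by Lemmas \ref{lem:pos} and \ref{lem:escape}. They cannot collide, since $\chi$ takes distinct values at them. A limit of regular solutions is thus a regular solution. The regular solutions therefore form a covering of the rectangle. At $\nu=1/2$ we have $Z=d_M$ and there is one solution, so the covering has one sheet.

At $(\nu,U)=(1/2,\pi/2)$ the model is homogeneous and free. Up to a constant, the Bethe vector is the Slater determinant with the momenta $\pi(\frac{n+1}2-j)/M$. Its component with down spins at $y_1<\dots<y_n$ is $\prod_{i<j}\sin\big(\pi(y_j-y_i)/2M\big)>0$, so it is the Perron--Frobenius vector. Hence \eqref{eigen} equals the simple eigenvalue $\Lambda_k^{(M)}$ near this point. Both are real-analytic, so they agree on the rectangle.

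The logarithm of the $j$-th factor in \eqref{eigen} is $2\int_{x_j}^\infty D$. By \eqref{A:D} and the symmetry of $\sK$, the sum of these logarithms is
\begin{equation*}
2\int_0^\infty D\,\Big(\frac n2-N\Big)\,\dd x=2\int_0^\infty\frac{(1+\sK)[n/2-N]}{\sinh x}\,\dd x=2\int_0^\infty\frac{\chi_0-S}{\sinh x}\,\dd x\,.
\end{equation*}
Together with \eqref{A:B}, this is \eqref{logL}. \qed

\section{The correlation length}\label{sec:xi}

\begin{theorem}\label{thm:main}
Let $h=0$, $-1<\Delta\le1$ and $T>0$. For $k=0,1$ there is exactly one $k$-solution. Its functions $Z_k$ and $S_k$ satisfy $|S_k|\le1$ and
\begin{equation}\label{NLIE}
Z_k=\frac\tau{\sinh x}-\sR S_k\,.
\end{equation}
With $\mathcal B$ as in \eqref{A:B},
\begin{equation}\label{Lambda}
\ln\Lambda_k=2\beta+\mathcal B-2\int_0^\infty\frac{S_k(x)}{\sinh x}\,\dd x\,,
\end{equation}
the integral converging at $0$ as an improper integral. In particular, the correlation length is given by \eqref{xi}.
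\end{theorem}

The proof occupies the rest of this section. Note first that \eqref{Zinf} reads
\begin{equation}\label{bareinf}
Z=\tau D-\sK[k/2+N]\,.
\end{equation}
For any $k$-solution, $S$ is bounded by \eqref{cross}, and $Z-\tau/\sinh x$ is bounded by \eqref{bareinf}. In view of \eqref{A:D}, equations \eqref{bareinf} and \eqref{NLIE} are then equivalent. In particular,
\begin{equation}\label{apriori}
|\,\tau/\sinh x_j-\ell_j\,|\le\|R\|_1\sup|S|\,.
\end{equation}

\subsection{The limit $M\to\infty$}

\begin{lemma}\label{lem:limit}
Any Trotter sequence with $M-k$ even has a subsequence along which every root $x_j$ of the regular solution converges. The limit is a $k$-solution which satisfies $|S|\le1$ and \eqref{Lambda}.
\end{lemma}

We call such limits {\it limit solutions}.

\Proof Add an index $M$ to the quantities of Section \ref{sec:Bethe}. The function $\sR S_M$ and its first two derivatives are bounded uniformly in $M$, and $d_M\to\tau/\sinh x$. By \eqref{dressed} and Lemmas \ref{lem:pos} and \ref{lem:escape}, each root stays in a compact subset of $(0,\infty)$, and $x_j=\OO(1/j)$. Choose a subsequence along which all roots converge and $Z_M$ converges locally uniformly. Then $S_M\to S$ almost everywhere. So \eqref{dressed} becomes \eqref{NLIE}, and \eqref{cross} is preserved. The limit is a $k$-solution.

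By Proposition \ref{prop:Trotter} and \eqref{logL}, it remains to prove that
\begin{equation}\label{anomaly}
\int_0^\infty\frac{S_M}{\sinh x}\,\dd x\ \longrightarrow\ \frac{\ln2}2+\lim_{\epsilon\to0}\int_\epsilon^\infty\frac S{\sinh x}\,\dd x\,.
\end{equation}
On $(\epsilon,\infty)$ dominated convergence applies. Take $\epsilon$ small and $Y$ large. On $(0,\epsilon)$ the function $\chi=M/2-d_M+\sR S_M$ increases, and $S_M=\mathfrak s(\chi)$, where $\mathfrak s(y)$ is $y$ minus the nearest integer. Hence
\begin{equation*}
\frac{S_M}{\sinh x}\,\dd x=\frac{\mathfrak s(\chi)}{\chi'\sinh x}\,\dd\chi\,.
\end{equation*}

Where $\chi\le Y$, we have $x=\OO(Y/M^2)$ and $\chi'\sinh x=\chi\,(1+\mathrm o(1))$. This part of the integral tends to $\int_0^Y\mathfrak s(y)\,\dd y/y$. By the Fourier series of $\mathfrak s$, the latter tends to $\frac12\ln2$ as $Y\to\infty$.

On the rest of $(0,\epsilon)$, write $\chi'\sinh x=\mathfrak h+\mathfrak e$ with $\mathfrak h=-d_M'\sinh x$. Then $\mathfrak e=\OO(\epsilon)$, $\mathfrak e'=\OO(1)$ and
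\begin{equation*}
\frac1{\mathfrak h}=\frac{\pi\tanh x}{M\sin U}+\frac{2\pi\sin U}{M\sinh2x}\,.
\end{equation*}
The two terms are monotone, and they are $\OO(\epsilon)$ and $\OO(1/Y)$ respectively. So the supremum and the total variation of $1/(\mathfrak h+\mathfrak e)$ are $\OO(\epsilon+1/Y)$. As $\mathfrak s$ has a bounded primitive, the integral over this part, or over any of its subintervals, is $\OO(\epsilon+1/Y)$. Letting $M\to\infty$, then $Y\to\infty$ and $\epsilon\to0$, we obtain both the convergence of the improper integral and \eqref{anomaly}. \qed

\subsection{Uniqueness for $\Delta\ge0$}

Take two $k$-solutions. The function $N-\tilde N$ is bounded and has compact support, and $Z-\tilde Z=-\sK(N-\tilde N)$. If $N(x)>\tilde N(x)$, then $\tilde x_j\le x<x_j$ for some $j$, and \eqref{cross} gives $Z(x)\ge\ell_j\ge\tilde Z(x)$. Consequently
\begin{equation*}
0\le\int_0^\infty(Z-\tilde Z)(N-\tilde N)\,\dd x=-\big(N-\tilde N,\sK(N-\tilde N)\big)\,.
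\end{equation*}
For $\nu<1/2$ we have $\widehat K>0$, so $N=\tilde N$. For $\nu=1/2$ we have $Z=\tau/\sinh x$, and uniqueness is immediate.

\subsection{Uniqueness for $\Delta<0$}

Fix $\nu>1/2$. Since $D>0$ and $-\sK$ has a non-negative kernel, \eqref{bareinf} has the following consequence.
\begin{itemize}
\item[($\ast$)] Let $(x_j)$ and $(x_j')$ be $k$-solutions for parameters $\tau>\tau'$, with $x_j\ge x_j'$ for all $j$. Then the function $Z$ of the first exceeds that of the second everywhere, and so $x_j\ne x_j'$ for all $j$.
\end{itemize}

Let $(\tilde x_j)$ be any $k$-solution, with parameter $\tilde\tau$, and let $\tau>\tilde\tau$. We claim that every limit solution at $\tau$ satisfies $x_j\ge\tilde x_j$ for all $j$. By \eqref{apriori} we can choose $\tau_1>\tau$ and $j_0$ such that
\begin{itemize}
\item every limit solution at $\tau_1$ has $x_j>\tilde x_j$ for all $j$;
\item every limit solution with parameter in $[\tau,\tau_1]$ has $x_j>\tilde x_j$ for $j>j_0$.
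\end{itemize}
Suppose that a limit solution at $\tau$ has $x_j<\tilde x_j$ for some $j\le j_0$. Along the Trotter sequence which produces it, consider $\min_{j\le j_0}(x_j^{(M)}-\tilde x_j)$ as a function of $U$. It is continuous by Proposition \ref{prop:finite}. For large $M$ it is negative at $U_M$ and positive at $\pi\tau_1/M$, so it vanishes in between. Applying Lemma \ref{lem:limit} at these zeros, we get a limit solution with parameter in $[\tau,\tau_1]$ which dominates $(\tilde x_j)$ and has a term in common with it. This contradicts $(\ast)$ and proves the claim.

In the same way, every limit solution at $\tau<\tilde\tau$ satisfies $x_j\le\tilde x_j$. Here $\tau_1$ is replaced by a small positive parameter, at which $x_j<\tilde x_j$ for all $j$, by \eqref{apriori} and Lemma \ref{lem:escape}.

Now let $\tau\to\tilde\tau$ from both sides. A diagonal argument gives two limit solutions at $\tilde\tau$ with $x_j^-\le\tilde x_j\le x_j^+$. Both satisfy \eqref{Lambda}, and $S^+-S^-=(1+\sK)(N^+-N^-)$. By \eqref{A:D},
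\begin{equation*}
0=\int_0^\infty\frac{S^+-S^-}{\sinh x}\,\dd x=\int_0^\infty D\,(N^+-N^-)\,\dd x\,.
\end{equation*}
The exchange of integrals is legitimate because $N^+-N^-$ is bounded, non-negative and compactly supported. Since $D>0$, we conclude that $N^+=N^-$. Every $k$-solution thus equals a limit solution. The bounds just proved place any $k$-solution between the same $x^-$ and $x^+$, so the solution is unique. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Low-temperature behaviour}\label{sec:low}

\begin{theorem}\label{thm:lowT}
Let $h=0$ and $T\to0$. For $-1<\Delta<1$ and any $0<\sigma<\min\{1,4\nu/(1-\nu)\}$,
\begin{equation}
\frac1\xi=\frac{\pi(1-\nu)\,T}{v}\,\big(1+\OO(T^\sigma)\big)\,,\qquad v=\frac{2\pi\sin\zeta}\zeta\,.
\end{equation}
For $\Delta=1$,
\begin{equation}
\frac1\xi=\frac T2\bigg(1-\frac1{2\ln(1/T)}+\OO\Big(\frac{\ln\ln(1/T)}{\ln^2(1/T)}\Big)\bigg)\,.
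\end{equation}
\end{theorem}

\Proof Drop the index $k$, and put $X=\ln\tau$ and $\Phi=S^2/2-1/24$. As $S$ jumps from $1/2$ to $-1/2$ at each root, $\Phi$ is continuous. Moreover $\Phi'=-SZ'$ between the roots, and $S(\infty)=k(1-\nu)$.

We first estimate oscillatory integrals. By \eqref{NLIE}, $Z-\tau/\sinh x$ and its first two derivatives are bounded uniformly in $\tau$. On $(0,X-C)$ we therefore have $Z\ge\ell_1$, and $1/Z'$ is monotone and $\OO(\e^{x-X})$. There, $S$ and $\Phi$ are periodic functions of $Z$ with zero mean. Integration by parts gives
\begin{equation}\label{osc}
\Big|\int_0^xS\,\Big|+\Big|\int_0^x\Phi\,\Big|\le C\min\big\{\e^{x-X},\,1+(x-X)_+\big\}\,,\qquad x>0\,.
\end{equation}
Consequently $\int Sg$ and $\int\Phi g$ are $\OO(1/\tau)$ whenever $g$ and $g'$ are $\OO(\e^{-2x})$.

Next, differentiate \eqref{NLIE} and multiply by $S\tanh x$:
\begin{equation*}
\frac{\tau S}{\sinh x}=\tanh x\,\big[\Phi'-S\,(\sR S)'\big]\,.
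\end{equation*}
Integrate the first term by parts and replace $\tanh x$ by $1$ in the second. By \eqref{osc},
\begin{equation*}
\tau\int_0^\infty\frac S{\sinh x}\,\dd x=\Phi(\infty)-\int_0^\infty S\,(\sR S)'\,\dd x+\OO(1/\tau)\,.
\end{equation*}
The kernel in $(\sR S)'$ is $R'(x-y)-R'(x+y)$. Its first part is antisymmetric, so its contribution to the integral over $(0,Y)$ is
\begin{equation*}
\int_0^Y\!\dd x\int_Y^\infty\!\dd y\ R'(x-y)\,S(x)S(y)\ \longrightarrow\ \tfrac12\,S(\infty)^2\,\widehat R(0)\,,\qquad Y\to\infty\,.
\end{equation*}
Let $P(x)=\int_0^xS$. Integrating by parts twice in the second part, and using $1-\widehat R(0)=1/(2-2\nu)$, we arrive at
\begin{equation}\label{virial}
\tau\int_0^\infty\frac S{\sinh x}\,\dd x=\frac{k(1-\nu)}4-\frac1{24}-\mathcal X+\OO(1/\tau)\,,\qquad
\mathcal X=-\int_0^\infty\!\!\int_0^\infty R'''(x+y)P(x)P(y)\,\dd x\,\dd y\,.
\end{equation}

If $\nu>0$, then $R'''(x)=\OO(\e^{-\sigma x/2})$, and \eqref{osc} gives $\mathcal X=\OO(\tau^{-\sigma})$. By \eqref{xi}, $1/\xi=(1-\nu)(1+\OO(\tau^{-\sigma}))/2\tau$, which is the first assertion.

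Now let $\nu=0$, so that $\tau=1/T$. Lemma \ref{lem:pos} gives $x_1\le X+C$. Beyond $x_1$ we have $S=k/2-\tau/\sinh x+\sR S$. Since $R\ge0$, $\int R=1/2$ and $R=\OO(x^{-2})$, the bounded function $u(s)=|S(X+s)-k|$ satisfies
\begin{equation*}
u(s)\le\frac C{1+s}+\int_0^\infty R(s-s')\,u(s')\,\dd s'\,,\qquad s>0\,.
\end{equation*}
The integral operator here maps $(c+s)^{-1}$ to at most $\big(\frac12+\OO(c^{-1}\ln c)\big)(c+s)^{-1}$. Taking $c$ large and iterating, we get $u(s)\le C/(1+s)$.

Thus $P(x)-k(x-X)_+$ is $\OO(\e^{x-X})$ for $x\le X$ and $\OO(\ln(2+x-X))$ for $x\ge X$. With \eqref{A:XXX}, this gives
\begin{equation*}
\mathcal X=k\int_{2X}^\infty R(x)\,\dd x+\OO\Big(\frac{\ln X}{X^2}\Big)=\frac k{8X}+\OO\Big(\frac{\ln X}{X^2}\Big)\,.
\end{equation*}
The second assertion follows from \eqref{virial} and \eqref{xi}. \qed

\appendix

\section{Fourier transforms}

We write $\widehat g(\kappa)=\int_\R g(x)\e^{i\kappa x}\dd x$, $A=\pi\kappa/2\nu$ and $B=\pi\kappa/2$. The basic formula is
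\begin{equation}
\vth_\psi'(x)=\frac\nu\pi\,\frac{\sin2\nu\psi}{\cosh2\nu x-\cos2\nu\psi}\,,\qquad \widehat{\vth_\psi'}=\frac{\sinh(A-\psi\kappa)}{\sinh A}\,.
\end{equation}
The resolvent kernel $R$ is defined by $\widehat R=\widehat K/(1+\widehat K)$, so that
\begin{equation}\label{A:R}
1+\widehat K=\frac{2\sinh(A-B)\cosh B}{\sinh A}\,,\qquad \widehat R=\frac1{2\cosh B}\cdot\frac{\sinh(A-2B)}{\sinh(A-B)}\,.
\end{equation}
For $\nu>0$, the location of the poles of $\widehat R$ shows that $R$ and its derivatives are $\OO(\e^{-\sigma'|x|})$ for every $\sigma'<\min\{1,2\nu/(1-\nu)\}$.

For $\nu\le1/2$, \eqref{A:R} exhibits $R$ as the convolution of $1/(2\pi\cosh x)$ with a non-negative function of mass $(1-2\nu)/(1-\nu)\le1$. Hence
\begin{equation}\label{A:norms}
R\ge0\,,\qquad \|R\|_1\le\frac12\,,\qquad \|R'\|_1\le\frac1\pi\,.
\end{equation}
It also follows that $R$ is continuous in $\nu\in[0,1)$ for the $L^1$ norm, and that the $L^1$ norms of its derivatives are locally bounded in $\nu$. At $\nu=0$ the non-negative function is $2/(4x^2+\pi^2)$, and so
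\begin{equation}\label{A:XXX}
R(x)=\frac1{4x^2}+\OO(x^{-4})\,,\qquad R^{(p)}(x)=\OO(x^{-2-p})\,,\qquad x\to+\infty\,.
\end{equation}

The transform of $-d_M'(|x|)$ is $M\cosh(B-U\kappa)/\cosh B$, and that of $\chi_0'$ is $1+\widehat K$ times this. Therefore
\begin{equation}\label{A:d}
\chi_0=(1+\sK)\big[M/2-d_M\big]\,.
\end{equation}
The transform of $\ln\coth(|x|/2)$ is $\pi\kappa^{-1}\tanh B$, and that of $\ln(1+\sin^2\zeta/\sinh^2\nu x)$ is $2(1+\widehat K)$ times this. Differentiating in $x$ gives
\begin{equation}\label{A:D}
D=(1+\sK)\big[1/\sinh x\big]\,.
\end{equation}

Finally, $\ln(\sa/\ssb)=\int_\R\sinh(A-B)\sinh(B-U\kappa)\,(\kappa\sinh A)^{-1}\dd\kappa$. Combining this with Parseval's formula, we find
\begin{equation}\label{A:B}
\begin{split}
\mathcal B_M:=M\ln\frac\ssb\sa+2\int_0^\infty\frac{\chi_0}{\sinh x}\,\dd x
&=M\int_\R\frac{\sinh(A-B)\,\sinh U\kappa}{\kappa\,\sinh A\,\cosh B}\,\dd\kappa\\
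&\longrightarrow\ \mathcal B:=\pi\tau\int_\R\frac{\sinh(A-B)}{\sinh A\,\cosh B}\,\dd\kappa
\end{split}
\end{equation}
along any Trotter sequence, whatever the parity of $M$.

\end{document}
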